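\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathrm P}
\newcommand{\bE}{\mathrm E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\T}{\mathsf T}
\newcommand{\gk}{\kappa}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ns}[1]{\|#1\|_{\rm s}}
\newcommand{\nw}[1]{\|#1\|_{\rm w}}

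\begin{document}

\title[Sharp asymptotics for the Swiss cheese]{Sharp asymptotics and contiguity for the Swiss cheese large deviations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simple random walk on $\Z^3$ on the event that it visits at most $bn$ sites in $n$ steps, where $b$ is smaller than the escape probability. The probability of this event is known on a logarithmic scale from the work of van den Berg, Bolthausen and den Hollander and of Phetpradap. Erhard and Poisat obtained a law of large numbers, modulo shifts, for the conditioned walk. We prove three results, each for every such $b$. First, the probability is equivalent to $C(b)\,n^{1/3}\exp(-I(b)n^{1/3})$, with a constant given by a regularized determinant. Second, the conditioned walk and a walk in an explicit drift field are mutually contiguous up to time $sn$ for every $s<1$, and their total variation distance tends to zero on subintervals of length $o(n)$. Third, we identify the Gaussian fluctuations of the occupation measure. The proofs rest on a second-order expansion of the range whose remainder has exponential tails of arbitrarily large rate.
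\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S=(S_n)_{n\ge0}$ be the simple random walk on $\Z^3$. We write $\bP_x$ and $\bE_x$ for its law and expectation from $x$, and $\bP=\bP_0$. The number of visited sites $R_n=\#\{S_1,\dots,S_n\}$ satisfies $R_n/n\to\gk$ almost surely, where $\gk$ is the probability of never returning to the origin. We fix $b\in(0,\gk)$ and study the event $\{R_n\le bn\}$. Its length scale and the corresponding occupation measure are
\[
N:=n^{1/3},\qquad \cL_n:=\frac1n\sum_{i=1}^n\delta_{S_i/N}.
\]
For a function $g$ on $\R^3$ we put $g_N(x):=g(x/N)$, $x\in\Z^3$.

\subsection{Moderate deviations and the tube property}
Define
\begin{equation}\label{eq:I}
I(b):=\inf\Big\{\frac16\int|\nabla\phi|^2\colon \phi\in H^1(\R^3),\ \int\phi^2=1,\ \int(1-e^{-\gk\phi^2})\le b\Big\}.
\end{equation}
This is one third of the function called $I$ in \cite{BBH,EP}. The next result was proved for the Wiener sausage in \cite{BBH} and for the walk in \cite{Ph}.

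\begin{theorem}[Van den Berg, Bolthausen and den Hollander; Phetpradap]
As $n\to\infty$, $\log\bP(R_n\le bn)=-I(b)N+o(N)$.
\end{theorem}

The heuristic explanation given in \cite{BBH} is the \emph{Swiss cheese} strategy. On scale $N$ the path follows a drift proportional to $\nabla\phi/\phi$, with $\phi$ a minimizer, and near $Nx$ it misses a fraction $e^{-\gk\phi^2(x)}$ of the sites. Asselah and Schapira \cite{AS1,AS2} proved that the conditioned walk folds on scale $N$. Erhard and Poisat \cite{EP} proved that the minimizer is unique modulo shifts for almost every $b$, and that it describes the conditioned walk in the following sense.

\begin{theorem}[Erhard and Poisat: tube property]\label{thm:tube}
Suppose that \eqref{eq:I} has a unique minimizer $\phi\ge0$ modulo shifts. Let $\mathcal U$ be a neighbourhood of the orbit of $\phi^2\dd x$ in the Mukherjee--Varadhan topology \cite{MV}. For all small $\gep>0$ there is $c>0$ such that, for large $n$ and given $R_n\le bn$, the orbit of the empirical measure of the points $S_{i\lfloor\gep N^2\rfloor}/N$, $0\le i<n/\lfloor\gep N^2\rfloor$, lies outside $\mathcal U$ with probability at most $e^{-cN}$.
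\end{theorem}

These results do not see factors $e^{o(N)}$, so they cannot compare the law of the conditioned walk with that of the drifted walk. The purpose of this paper is to make that comparison.

\subsection{The minimizer and its second variation}
By \cite[Theorem 4, Lemmas 11 and 12]{BBH}, minimizers of \eqref{eq:I} exist. Up to a shift and a sign, each is positive, radial and strictly decreasing, saturates the last constraint, and solves $H\phi=0$, where
\begin{equation}\label{eq:H}
\theta:=e^{-\gk\phi^2},\qquad U:=\gl\gk\theta-\mu,\qquad H:=-\tfrac16\Delta+U
\end{equation}
for some multipliers $\gl,\mu$. The linearization of this equation is $H-V$, with
\[
V:=2\gl\gk^2\phi^2\theta.
\]
Let $\cT$ be the space of those $\eta\in H^1(\R^3)$ that are orthogonal in $L^2$ to $\phi$, to $\theta\phi$ and to the three functions $\phi\,\partial_i\theta$. The first two conditions linearize the constraints, and the other three remove the shifts.

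\begin{proposition}[Non-degeneracy]\label{pr:nondeg}
For every $b\in(0,\gk)$ the positive radial minimizer $\phi$ is unique, and $0<\mu<\gl\gk$. The eigenvalues $\beta_1\ge\beta_2\ge\dots>0$ of the form $\ip\eta{V\eta}$ relative to $\ip\eta{H\eta}$ on $\cT$ satisfy $\beta_1<1$ and $\sum_i\beta_i^2<\infty$.
\end{proposition}

\subsection{Sharp asymptotics}
Let $H^{-1}$ be the inverse of $H$ on $\phi^\perp$, extended by $H^{-1}\phi=0$. Set
\[
\gamma:=\int V(\partial_1\phi)^2,\qquad \sigma^2:=2\gk^2\ip{\theta\phi}{H^{-1}(\theta\phi)},\qquad \beta_0:=\frac{2\gk^2}{\sigma^2}\int V\big(H^{-1}(\theta\phi)\big)^2,
\]
and denote the regular part of the kernel of $H^{-1}$ on the diagonal by
\[
\mathsf r(x):=\int_0^\infty\Big(e^{-tH}(x,x)-\phi^2(x)-\Big(\frac3{2\pi t}\Big)^{3/2}\Big)\dd t .
\]

\begin{theorem}[Sharp asymptotics]\label{thm:sharp}
For every $b\in(0,\gk)$, as $n\to\infty$,
\[
\bP(R_n\le bn)=(1+o(1))\,C(b)\,n^{1/3}\,e^{-I(b)n^{1/3}},
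\]
where
\[
C(b)=\frac{(\int\phi)^2}{\gl\sigma\sqrt{2\pi}}\Big(\frac{\gamma}{\pi e}\Big)^{3/2}\exp\Big(\frac12\int V\mathsf r-\frac{\beta_0}2\Big)\prod_{i\ge1}\frac{e^{-\beta_i/2}}{\sqrt{1-\beta_i}}\in(0,\infty).
\]
\end{theorem}

\subsection{Contiguity and fluctuations}
Choose $z\in\Z^3$ with probability proportional to $\phi_N(z)$. Then run, from the origin, the nearest-neighbour walk with conductances $\phi_N(x-z)\phi_N(y-z)$. We call its law $\bP^\phi_n$. This is the drifted walk of the heuristic picture, with a random centre. Two sequences of laws are \emph{mutually contiguous} if they have the same sequences of events of vanishing probability.

\begin{theorem}[Contiguity]\label{thm:contig}
Let $b\in(0,\gk)$ and $s\in(0,1)$.
\begin{enumerate}
\item[(i)] The laws of $(S_i)_{i\le sn}$ under $\bP(\,\cdot\,|R_n\le bn)$ and under $\bP_n^\phi$ are mutually contiguous.
\item[(ii)] If $J_n\subset[0,sn]$ are intervals of length $o(n)$, the total variation distance between the two laws of $(S_i)_{i\in J_n}$ tends to zero.
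\end{enumerate}
\end{theorem}

Thus every property that the drifted walk has with high probability before time $sn$, on any scale, passes to the conditioned walk. For the last theorem, define the \emph{centre} $z_n$ as a minimum point of
\[
\Phi_n(z):=\int\theta(x-z)\,\cL_n(\dd x).
\]
For bounded Lipschitz $g$, put
\[
\zeta_n(g):=\sqrt N\Big(\int g\,\dd\cL_n-\int g\phi^2\Big),\qquad
\zeta_n^*(g):=\sqrt N\Big(\int g(\cdot-z_n)\,\dd\cL_n-\int g\phi^2\Big).
\]
Convergence of such fields always refers to finitely many test functions.

\begin{theorem}[Fluctuations]\label{thm:clt}
Let $b\in(0,\gk)$. Under $\bP(\,\cdot\,|R_n\le bn)$,
\[
\big(z_n,\ S_n/N-z_n,\ (bn-R_n)/N^2,\ \zeta_n^*\big)
\]
converges in law, and the four limits are independent. The first two have density $\phi/\int\phi$. The third is exponential with rate $\gl$. The fourth is the centred Gaussian field, linear in $g$, with
\[
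\operatorname{Var}\zeta^*(g)=2\sup_{\eta\in\cT\setminus\{0\}}\frac{\ip{g\phi}\eta^2}{\ip\eta{(H-V)\eta}}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:contig}(i) is false for $s=1$. Indeed, $(R_n-bn)/N^2$ is tight for the conditioned walk, while Section \ref{sec:exp} shows that it has Gaussian fluctuations of order $\sqrt N$ under $\bP_n^\phi$. We prove nothing in dimensions $d\ge4$. There the analogue of $\sum\beta_i^2$ diverges, and we expect the statements themselves to change.
\end{remark}

The three theorems rely on splitting the range into a linear part and a remainder:
\[
X:=\sqrt N\,\zeta_n(\gk\theta),\qquad Y:=\frac{R_n-bn}{N^2}-X .
\]
Call a site \emph{even} if the sum of its coordinates is even, and define the finite measure
\[
\bQ(A):=\frac2{N^3}\sum_{y\text{ even},\ |y|\le2n}\bE_y\Big[\exp\Big(-N\int U\dd\cL_n\Big);A\Big].
\]
Since $\int U\phi^2=-I(b)$, the weight in this formula equals $e^{NI(b)-\gl X}$. So we shall have to integrate $e^{\gl X}$ against $\bQ$ over the event $\{X+Y\le0\}$. The main difficulty is the following estimate.

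\begin{proposition}[Uniform integrability]\label{pr:tail}
There are $C,\delta>0$ and $\gl'>\gl$ such that, for large $n$,
\begin{align}
\sqrt N\,\bQ(X\in[t,t+1])&\le C,&& t\in\R,\label{eq:tail1}\\
\sqrt N\,\bQ\big(X\in[t,t+1],\ X+Y\le0,\ |\zeta_n(\nabla\theta)|\le1\big)&\le Ce^{-\gl't},&&0\le t\le\delta N.\label{eq:tail2}
\end{align}
\end{proposition}

We end with some background and the sources of our tools. Sharp large deviation asymptotics for sums go back to Cram\'er and to Bahadur and Ranga Rao \cite{BR}. For a fixed smooth functional of an empirical measure, Laplace approximations were developed in \cite{B87,BDT,KL}. The scheme of Section \ref{sec:main} (tilt, remove the zero modes, compute a Gaussian integral) is the classical one. Those results do not apply to the range, which is not a smooth functional of $\cL_n$ and depends on the path down to the lattice scale. Mixtures of drifted processes with weight $\phi/\int\phi$ appear as weak limits for self-attracting walks \cite{BS} and for the mean-field polaron \cite{BKM}. The question of the law of the centre in the present model was raised in \cite{EP}. Walks on product conductances are studied in \cite{Li,Bou}, and their relation to the Swiss cheese and to random interlacements is discussed in \cite{Sz}. The recent paper \cite{BBH26} treats the capacity of the Wiener sausage, on a logarithmic scale. The comparison of range and local time in Appendix \ref{app:block} is a discrete form of the martingale method of Le Gall \cite{LG}. The main new ingredients are the exponential estimates of Section \ref{sec:expo} and their transfer, in Lemma \ref{lem:slice}, to events of probability of order $N^{-1/2}$.

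Section \ref{sec:nondeg} proves Proposition \ref{pr:nondeg}. Section \ref{sec:main} derives Theorems \ref{thm:sharp} and \ref{thm:clt} from Proposition \ref{pr:tail} and a local limit theorem, both of which are proved in Section \ref{sec:exp}. Section \ref{sec:contig} proves Theorem \ref{thm:contig}. Two technical lemmas are left to the appendix.

\section{Proof of Proposition \ref{pr:nondeg}: Non-degeneracy}\label{sec:nondeg}

The theorem of Serrin and Tang is used here as in \cite{EP}. The sign-change argument in Step 3 is standard, see \cite{CGNT}. The use of dilations and of the Morse index in Step 4 is close to an argument in \cite{LRN}.

\medskip\noindent\textbf{Step 1.} \emph{The multipliers.}
Let $\phi$ be a positive radial minimizer. As a positive eigenfunction, it is the ground state of $-\frac16\Delta+\gl\gk\theta$, whose essential spectrum starts at $\gl\gk$. Hence $\gl\gk\int\theta\phi^2<\mu\le\gl\gk$. Since $0<\theta<1$, this forces $\gl>0$ and $\mu>0$. If $\mu=\gl\gk$, then $\phi$ is superharmonic, so $\phi(x)\ge c/|x|$ at infinity, contradicting $\phi\in L^2(\R^3)$. Thus $a:=\mu/(\gl\gk)\in(0,1)$. The function $\psi:=\sqrt\gk\,\phi(\cdot/\sqrt{6\gl\gk})$ satisfies
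\begin{equation}\label{eq:psi}
-\Delta\psi=F(\psi),\qquad F(u):=(a-e^{-u^2})u,
\end{equation}
and $\mathcal R(\psi)=b/\gk$, where $\mathcal R(\psi):=\int(1-e^{-\psi^2})/\int\psi^2$.

\medskip\noindent\textbf{Step 2.} \emph{Ground states.}
Now let $a\in(0,1)$ be arbitrary. We have
\begin{equation}\label{eq:rho}
uF'(u)-F(u)=2u^3e^{-u^2},\qquad F(u)=2u^3e^{-u^2}\varrho(u^2),
\end{equation}
where $\varrho(v):=a\frac{e^v-1}{2v}-\frac{1-a}{2v}$ is strictly increasing. So there is $u_0>0$ such that $F\le0$ on $(0,u_0]$, while on $(u_0,\infty)$ the function $F$ is positive and $uF'/F$ decreases. Under these conditions \cite[Theorem 1]{ST} states that \eqref{eq:psi} has at most one positive radial solution vanishing at infinity.

The nonlinearity is odd and subcritical, $F'(0)<0$, and $\int_0^uF>0$ for large $u$. By \cite[Theorems 1 and 2]{BL}, such a solution $\psi=\psi_a$ therefore exists. It is decreasing, decays exponentially, and minimizes $\int|\nabla\psi|^2$ at a fixed value of $\int_{\R^3}\int_0^{\psi}F$. The second-order condition for this minimum reads
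\begin{equation}\label{eq:morse}
\ip v{Av}\ge0\quad\text{whenever }v\perp F(\psi),\qquad A:=-\Delta-F'(\psi).
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{The kernel of $A$.}
Direct computation gives
\[
A\psi=-2\psi^3e^{-\psi^2},\qquad A(x\cdot\nabla\psi)=2F(\psi).
\]
By the first identity and \eqref{eq:morse}, $A$ has exactly one negative eigenvalue. Its essential spectrum starts at $1-a>0$. A nonzero radial $v\in\ker A$ would be the second radial eigenfunction, so it would change sign exactly once, at some radius $r_0$. It would be orthogonal to both right-hand sides above. By \eqref{eq:rho} it would then be orthogonal to $\psi^3e^{-\psi^2}[\varrho(\psi^2)-\varrho(\psi^2(r_0))]$. This is impossible, since that function also changes sign exactly at $r_0$.

In the sector of spherical harmonics of degree one, the radial derivative of $\psi$ is a zero mode of constant sign, hence the simple ground state. The higher sectors are then strictly positive. Thus $\ker A$ is spanned by the $\partial_i\psi$.

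\medskip\noindent\textbf{Step 4.} \emph{The value of $b$ determines $a$.}
By Step 3 and the implicit function theorem in radial $H^2$, $\psi_a$ lies on a $C^1$ curve of solutions $\tilde\psi_{a'}$. Each is a zero mode of $-\Delta-a'+\exp(-\tilde\psi_{a'}^2)$. This is a small bounded perturbation of an operator whose lowest eigenvalue $0$ is simple and isolated. So $\tilde\psi_{a'}$ is positive and equals $\psi_{a'}$. Hence $a\mapsto\psi_a$ is $C^1$, and $A\partial_a\psi=\psi$.

Suppose that the derivative of $a\mapsto\mathcal R(\psi_a)$ vanishes somewhere. As $\ip\psi{x\cdot\nabla\psi}\ne0$, there is $c$ with $v:=\partial_a\psi+c\,x\cdot\nabla\psi\perp\psi$. Since $\mathcal R$ is invariant under dilations, its derivative in the direction $v$ vanishes. This gives $v\perp\psi e^{-\psi^2}$, and so $v\perp F(\psi)$. Now $Av=\psi+2cF(\psi)$, so $\ip v{Av}=0$. By \eqref{eq:morse}, $Av$ is a multiple of $F(\psi)$. Then so is $\psi$, which is absurd.

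Hence $a\mapsto\mathcal R(\psi_a)$ is strictly monotone. So $b$ determines $\psi$, and $\int\phi^2=1$ determines $\gl$ and $\phi$.

\medskip\noindent\textbf{Step 5.} \emph{The eigenvalues.}
If equality holds in \eqref{eq:morse}, then $Av=2cF(\psi)$ for some $c$, so $v-c\,x\cdot\nabla\psi\in\ker A$. Since $\ker A\perp F(\psi)$ and $\ip{x\cdot\nabla\psi}{F(\psi)}=-\frac12\int|\nabla\psi|^2$, we get $c=0$. In the original variables, $H-V\ge0$ on $\{\phi,\theta\phi\}^\perp$, with equality only on the span of the $\partial_i\phi$. Moreover
\begin{equation}\label{eq:zero}
H\partial_i\phi=V\partial_i\phi=-\gl\gk\,\phi\,\partial_i\theta,
\end{equation}
so this span meets $\cT$ only in $0$. The operator $H$ has a spectral gap, and $H^{-1}$ maps $L^2$ into $H^2\subset L^\infty$. Hence $\phi H^{-1}\phi$ is Hilbert--Schmidt, that is,
\begin{equation}\label{eq:S4}
\phi H^{-1/2}\text{ belongs to the Schatten class of order }4.
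\end{equation}
As $V\le C\phi^2$, we obtain $\sum\beta_i^2<\infty$. In particular $\beta_1$ is attained, so $\beta_1<1$.\qed

\medskip
We shall also use that $\phi$ decays exponentially, because $U(\infty)>0$, and that $|\partial^\alpha\phi|\le C_\alpha\phi$ for every $\alpha$, by Harnack's inequality and interior elliptic estimates.

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:clt}: Sharp asymptotics and fluctuations}\label{sec:main}

\subsection{The limiting Gaussian field}
Equip $H^1\cap\phi^\perp$ with the scalar product $\ip\cdot{H\cdot}$. Let $\eta_0$ be the normalization of $H^{-1}(\theta\phi)$, let $\eta_{-i}:=\partial_i\phi/\sqrt\gamma$ for $i=1,2,3$, and let $\eta_1,\eta_2,\dots\in\cT$ be normalized eigenvectors for $\beta_1,\beta_2,\dots$. By \eqref{eq:zero} they form an orthonormal basis. With independent standard Gaussian variables $(\omega_i)_{i\ge-3}$, define
\[
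\zeta(g):=\sqrt2\sum_i\omega_i\ip{g\phi}{\eta_i},\qquad
Y_\infty:=-\frac1{2\gl}\Big(\int V\mathsf r+\sum_{i,j}\ip{\eta_i}{V\eta_j}(\omega_i\omega_j-\delta_{ij})\Big).
\]
The last series converges in $L^2$ by \eqref{eq:S4}, and $\operatorname{Var}\zeta(g)=2\ip{g\phi}{H^{-1}(g\phi)}$. Writing $\mathfrak a:=2\gamma/(\gl\gk)$, we have
\begin{equation}\label{eq:coord}
\zeta(\gk\theta)=\sigma\omega_0,\qquad\zeta(\partial_i\theta)=-\mathfrak a\,\omega_{-i}/\sqrt{2\gamma}.
\end{equation}
When $\omega_0=0$,
\begin{equation}\label{eq:Yinf}
-2\gl Y_\infty=\int V\mathsf r-\beta_0+\sum_{i=1}^3(\omega_{-i}^2-1)+\sum_{i\ge1}\beta_i(\omega_i^2-1).
\end{equation}

\begin{proposition}[Local limit theorem]\label{pr:llt}
For each $K>0$, the image of the measure $\sqrt N\,\bQ(\,\cdot\cap\{|X|\le K\})$ under $(S_0/N,S_n/N,X,(Y,\zeta_n))$ converges weakly to
\[
\phi(x)\dd x\otimes\phi(x)\dd x\otimes\frac{1_{[-K,K]}(t)\,\dd t}{\sigma\sqrt{2\pi}}\otimes\operatorname{Law}\big((Y_\infty,\zeta)\,\big|\,\omega_0=0\big).
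\]
\end{proposition}

In the rest of this section we assume Propositions \ref{pr:tail} and \ref{pr:llt}.

\subsection{Removing the shifts}
Let $G_n$ be the event that $\cL_n$ is within bounded Lipschitz distance $\gep_n$ of a shift of $\phi^2\dd x$. If $\gep_n\to0$ slowly enough, then for large $n$
\begin{equation}\label{eq:good}
\bP(G_n^c\,|\,R_n\le bn)\le n^{-4}.
\end{equation}
To see this, fix a tolerance $\rho>0$. Convergence in the Mukherjee--Varadhan topology to the orbit of a probability measure implies weak convergence after shifts \cite[proof of Theorem 3.2]{MV}. So Theorem \ref{thm:tube} and Proposition \ref{pr:nondeg} place the empirical measure of Theorem \ref{thm:tube} within distance $\rho$ of a shift of $\phi^2\dd x$, outside an event of conditional probability $e^{-cN}$. The roughly $N/\gep$ pieces of path between the sampling times are independent, and each has diameter above $\rho N$ with probability at most $Ce^{-c\rho^2/\gep}$. For small $\gep$, the probability that a fraction $\rho$ of them do so is at most $e^{-2NI(b)}$. Otherwise the two empirical measures are within distance $C\rho$. This proves \eqref{eq:good}.

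Let $\Phi(z):=\int\theta(x-z)\phi^2(x)\dd x$. Since $1-\Phi=(1-\theta)*\phi^2$, this function is radial and strictly increasing. By \eqref{eq:zero}, its Hessian at $0$ is $\mathfrak a$ times the identity. Fix a continuous probability density $\mathsf k$ supported in the unit ball, and put
\[
\Sigma_n:=\frac{2\mathfrak a^3}{N^{3/2}}\sum_{y\text{ even}}\mathsf k\big(-\sqrt N\,\nabla\Phi_n(-y/N)\big)\,1\big\{\gk\Phi_n(-y/N)\le\gk\Phi(0)+\delta\big\}.
\]
Here $\delta$ is as in Proposition \ref{pr:tail}, decreased if necessary. Only sites with $|y|\le2n$ contribute, so $\Sigma_n\le Cn^3$.

On $G_n$, the function $\Phi_n$ is within $o(1)$ of a shift of $\Phi$ in $C^2(\R^3)$. For small $\delta$, the set $\{\gk\Phi_n\le\gk\Phi(0)+\delta\}$ therefore contains a ball of fixed radius around $z_n$, and lies in a ball on which the Hessian of $\Phi_n$ is at least $\mathfrak a/2$. The nonzero terms of $\Sigma_n$ thus come from points $z=-y/N$ with $|z-z_n|\le C/\sqrt N$. At these points $\sqrt N\nabla\Phi_n(z)=\mathfrak a\sqrt N(z-z_n)+o(1)$. So $\Sigma_n$ is a Riemann sum for $\int\mathsf k$, and $\Sigma_n=1+o(1)$ uniformly on $G_n$.

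The term of index $y$ in the sum is the value of $\mathsf k(\zeta_n(\nabla\theta))1\{X\le\delta N\}$ on the path $y+S$. Define
\[
\dd\bM:=\mathfrak a^3\sqrt N\,e^{\gl X}\,\mathsf k(\zeta_n(\nabla\theta))\,1\{X+Y\le0,\ X\le\delta N\}\,\dd\bQ .
\]
For any shift-invariant path functional $F$ we then have $\bE[\Sigma_nF;R_n\le bn]=Ne^{-NI(b)}\bM(F)$. By \eqref{eq:good}, uniformly in $|F|\le1$,
\begin{equation}\label{eq:master}
\bE[F;R_n\le bn]=Ne^{-NI(b)}\bM(F)+o\big(\bP(R_n\le bn)\big).
\end{equation}

\subsection{Conclusion}
By Proposition \ref{pr:tail}, $\bM(|X|>K)\le Ce^{-cK}$. Apply Proposition \ref{pr:llt}, whose limit does not charge $\{X+Y=0\}$, and let $K\to\infty$. For bounded continuous $F_0,\dots,F_3\ge0$ we obtain
\begin{multline}\label{eq:Mlim}
\bM\big[F_0(S_0/N)F_1(S_n/N)F_2(-X-Y)F_3(\zeta_n)\big]\\
\longrightarrow\int F_0\phi\int F_1\phi\int_0^\infty F_2(u)e^{-\gl u}\dd u\ \frac{\mathfrak a^3}{\sigma\sqrt{2\pi}}\,\bE\big[e^{-\gl Y_\infty}\mathsf k(\zeta(\nabla\theta))F_3(\zeta)\,\big|\,\omega_0=0\big].
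\end{multline}
Take all $F_i=1$ and use \eqref{eq:coord} and \eqref{eq:Yinf}. The integral over $\omega_{-1},\omega_{-2},\omega_{-3}$ equals $(2\pi e)^{-3/2}(2\gamma)^{3/2}\mathfrak a^{-3}$. Each $\omega_i$ with $i\ge1$ contributes $e^{-\beta_i/2}(1-\beta_i)^{-1/2}$. Hence $\bM(1)\to C(b)$, and \eqref{eq:master} proves Theorem \ref{thm:sharp}.

By \eqref{eq:master}, it suffices to prove Theorem \ref{thm:clt} for the path $S-S_0$ under $\bM/C(b)$. Also $\bM(G_n^c)\to0$. Choose $\mathsf k$ supported in a ball of small radius $\rho$. On $G_n$, the centre of $S$ then lies within $C\rho/\sqrt N$ of $0$, $\bM$-almost surely. So the four variables in the theorem equal $-S_0/N+o(1)$, $S_n/N+o(1)$, $-X-Y$ and $\zeta_n+O(\rho)$. Under the normalized limit in \eqref{eq:Mlim}, the variables $\omega_{-i}$ are $O(\rho)$, and the $\omega_i$, $i\ge1$, are independent centred Gaussian variables of variance $(1-\beta_i)^{-1}$. Letting $\rho\to0$ gives the theorem, with $\operatorname{Var}\zeta^*(g)=2\sum_{i\ge1}\ip{g\phi}{\eta_i}^2/(1-\beta_i)$.\qed

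\section{Proof of Propositions \ref{pr:tail} and \ref{pr:llt}: Expansion of the range}\label{sec:exp}

The constants $c,C$ depend only on $b$. The constants $c',C',\delta$ may also depend on the test functions and the other fixed parameters, and $N$ is large depending on all of these. For functions on $\Z^3$, $\ip\cdot\cdot$ and $\|\cdot\|_1$ refer to counting measure.

\subsection{The tilted walk and its blocks}
Let $\Q_y$ be the law of the walk with conductances $\phi_N(x)\phi_N(x')$ started at $y$. Write $\E_y$ for its expectation and $Q^k(x,x')$ for its transition probabilities. Let $\mathsf P$ be the transition operator of the simple walk. Taylor's formula gives $\mathsf P\phi_N/\phi_N=1+N^{-2}U_N+O(N^{-4})$ uniformly. Hence, on paths of $k$ steps,
\begin{equation}\label{eq:density}
\frac{\dd\Q_y}{\dd\bP_y}=\frac{\phi_N(S_k)}{\phi_N(y)}\exp\Big(-N^{-2}\sum_{i<k}U_N(S_i)+O(kN^{-4})\Big).
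\end{equation}
The reversible probability measure is $\varpi=N^{-3}\phi_N^2(1+O(N^{-2}))$.

Put $M:=\lfloor N\rfloor$ and $\ell:=2\lfloor n/(2M)\rfloor=N^2+O(N)$. \emph{Block} $j$ is the path during $((j-1)\ell,j\ell]$, and $\cF_j$ is generated by the path up to time $j\ell$, with $\cF_{-1}$ trivial. The last $n-M\ell\le2N$ steps change $X$ and $Y$ by $O(1/N)$. The \emph{skeleton} $\hat S_j:=S_{j\ell}$, started at an even site, has kernel $\T:=Q^\ell$ and invariant law $\hat\varpi:=2\varpi1_{\rm even}$.

Let $\nu$ be the probability measure on even sites proportional to $\phi_N$. Write $\Q:=\Q_\nu$, $\E:=\E_\nu$ and $W:=1/\phi_N$. By \eqref{eq:density}, on $\cF_M$ and with a uniform error,
\begin{equation}\label{eq:QQ}
\dd\bQ=\Big(\int\phi+o(1)\Big)\,W(\hat S_M)\,1\{|S_0|\le2n\}\,\dd\Q .
\end{equation}
Under $\bQ$ the remaining steps are those of a simple walk, up to a density $1+o(1)$.

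Let $w_j$ be the indicator of the set visited by block $j$, and $l_j$ the local time of that block. Define
\[
p(x):=\E_{\hat\varpi}w_1(x),\qquad\xi_j:=\frac{w_j-p}{1-p}.
\]
Then $p\le\ell\varpi\le C\phi_N^2/N$, $|\xi_j|\le\min(1,w_j+2p)$ and $\|\xi_j\|_1\le CN^2$.

We shall use vectors $\Xi_j$ with finitely many coordinates. Each coordinate has the form $N^{-2}\ip{g_N}{l_j-\ell\varpi}$ or $N^{-2}\ip{g_N}{\xi_j}$, with $g$ bounded and Lipschitz. The first is always $\Xi_j^1=N^{-2}\ip{\gk\theta_N}{l_j-\ell\varpi}$. Put $\Xi_{[m]}:=\sum_{j\le m}\Xi_j$ and $\bZ_m:=\Xi_{[m]}/\sqrt N$. Then $\Xi^1_{[M]}=X+O(1/N)$, and a coordinate of $\bZ_M$ of the first kind equals $\zeta_n(g)+o(1)$. Let $\mathbf B$ be the Brownian motion whose coordinates at time one have the joint law of the corresponding variables $\zeta(g)$ (first kind) and $\gk\zeta(g)$ (second kind). Let $\Sigma$ be its covariance matrix.

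\begin{lemma}[Skeleton estimates]\label{lem:skel}
\begin{enumerate}
\item[(a)] There are $s_0>1$ and a ball $\mathcal B$ of even sites, of radius $CN$ and with uniform law $\upsilon$, such that for $s\in[\frac12,s_0]$
\[
\T(y,\cdot)\ge c_0\upsilon\quad(y\in\mathcal B),\qquad \T W^s\le(1-c)W^s+C1_{\mathcal B},
\]
with $c_0>0$. If $|F|\le W^s$, then $|\hat\varpi(F)|\le C$ and $|\T^jF-\hat\varpi(F)|\le Ce^{-cj}W^s$.
\item[(b)] For real $|\alpha|\le c'$ and every interval $J$ of length one,
\[
\E_y\big[e^{\alpha\cdot\Xi_{[m]}}W(\hat S_m);\Xi^1_{[m]}\in J\big]\le C'm^{-1/2}e^{m\Lambda_N(\alpha)}W^{1/2}(y)+C'e^{-c'm}W(y),
\]
where $\Lambda_N(\alpha)=\frac12\alpha\cdot\Sigma_N\alpha+O(|\alpha|^3)$ and $\Sigma_N\to\Sigma$. The covariance matrix of $\bZ_M$ under $\Q$ tends to $\Sigma$, and its mean tends to $0$.
\item[(c)] Let $m/N\to\tau>0$, $x_N/\sqrt N\to x$ and $y=O(N)$. If $F$ is bounded and continuous, with bounded support in its first variable, then
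\begin{multline*}
\sqrt N\,\E_y\big[W(\hat S_m)F(\Xi^1_{[m]}-x_N,\bZ_m,\hat S_m/N)\big]\\
\longrightarrow\frac{e^{-x^2/(2\tau\sigma^2)}}{\sigma\sqrt{2\pi\tau}}\iint\bE[F(t,\mathbf B_\tau,z)\,|\,\mathbf B^1_\tau=x]\,\phi(z)\,\dd t\,\dd z .
\end{multline*}
\end{enumerate}
\end{lemma}

We record three consequences. Put $L:=\lceil\log^2N\rceil$, and call an error \emph{negligible} if it is smaller than every power of $1/N$. Since $\nu(W^{1/2})\le C$, part (a) gives the \emph{mixing property}: under $\Q$, up to a negligible error in total variation, the blocks after $j+L/3$ are stationary and independent of $\cF_j$.

Next, let $q$ be the exponent conjugate to $s_0$. Apply H\"older's inequality under each $\Q_y$ and use $\nu W\le CN^{-3}$. For $j\ge M/4$ and $F\ge0$, this gives
\begin{equation}\label{eq:holder}
\E[W(\hat S_j)F;|S_0|\le2n]\le C\|F\|_{L^q(\Q)}+Ce^{-cN}\|F\|_\infty .
\end{equation}
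Finally, (b) with $\alpha=0$, applied from time $\lfloor m/2\rfloor$ on, and (a) bound $\E_y[W(\hat S_m);\Xi^1_{[m]}\in J]$ by $Cm^{-1/2}(1+e^{-cm}W(y))$. Hence, for $A\in\cF_j$ with $M/4\le j\le M-L$,
\begin{equation}\label{eq:local}
\bQ(A,X\in J)\le\frac{C\,\Q(A)}{\sqrt{M-j}}+N^{-2}\big(\Q(A)^{1/q}+e^{-cN}\big).
\end{equation}

Functions on $\Z^3$ will be measured in the negative Sobolev norms
\[
\|h\|_{(s)}^2:=N^{-3}\big\langle h,(1+N^2(1-\mathsf P))^{-s}h\big\rangle,\qquad \ns h:=\|h\|_{(9/10)},\qquad\nw h:=\|h\|_{(19/20)}.
\]
The subscripts stand for strong and weak: $\nw h\le\ns h\le\|h\|_{(0)}$.

\begin{lemma}[Block estimates]\label{lem:block}
\begin{enumerate}
\item[(a)] Let the initial law be bounded by $CN^{-3}$. Then $\E[|\xi_j(x)|\,|\,\cF_{j-2}]\le C/N$ for $j\ge1$, and for $1\le i<j<k$,
\[
\E|\xi_i(x)\xi_j(x)|\le CN^{-2},\qquad\E[\|\xi_i\xi_j\|_1\,|\,\cF_{j-2}]\le CN,\qquad\E\|\xi_i\xi_j\xi_k\|_1\le C.
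\]
The same bounds hold with $w$ in place of $\xi$. For $0\le u\le1$ and every $y$,
\begin{equation}\label{eq:kac}
\E_y\ip u{w_1}^2\le C(1+\|u\|_1)^{2/3}\,\E_y\ip u{w_1}.
\end{equation}
\item[(b)] Uniformly, $p=\gk\ell\varpi(1+O(1/N))$. If $|h|\le1$, the variable $\ip h{\xi_1-\gk(l_1-\ell\varpi)}$ has mean $O(N)$ under $\Q_y$, and $L^4$ norm $O(N\log N)$ under both $\Q_y$ and $\bP_y$, uniformly in $y$ and $h$.
\item[(c)] If $|h|\le h'$, then $\ns h\le\ns{h'}$. If $|h|\le1$, then $\ns h\le C(N^{-3}\|h\|_1)^{4/5}$. Moreover $\sup_y\E_y\exp(cN^2\ns{\,|\xi_1|\,}^2)\le C$.
\item[(d)] For the tilted or the simple walk, with initial law bounded by $CN^{-3}$,
\[
\big\|N^{-2}\ip h{\xi_1}\big\|_{L^{80/39}}\le C\nw h+C\|h\|_\infty N^{-1}\log N.
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix \ref{app}. All that matters about $80/39$ is that it exceeds $2$.

\subsection{Decomposition of the range}
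For $j\le M$ put
\[
f_j:=1-\prod_{i\le j}(1-\xi_i),\qquad\bar\theta:=(1-p)^M=\theta_N+O(\phi_N^2/N).
\]
Then $|f_j|\le C$ and $f_j-f_{j-1}=(1-f_{j-1})\xi_j$. The indicator of the set missed by the first $M$ blocks is $\bar\theta(1-f_M)$. Therefore
\begin{equation}\label{eq:range}
R_{M\ell}=\sum_x(1-\bar\theta(x))+\sum_{j\le M}\ip{\bar\theta}{\xi_j}-\sum_{j\le M}\ip{\bar\theta f_{j-1}}{\xi_j}.
\end{equation}
For an adapted sequence $h=(h_j)$ of functions, define
\[
B_k(h):=N^{-2}\sum_{j\le k}\ip{h_{j-1}}{\xi_j}.
\]
Set $c_N:=N^{-2}(\sum_x(1-\bar\theta(x))-bn)$, which is bounded, and $e_j:=N^{-2}\ip{\bar\theta}{\xi_j}-\Xi^1_j$. Then \eqref{eq:range} becomes
\begin{equation}\label{eq:Y1}
Y=c_N+\sum_{j\le M}e_j-B_M(\bar\theta f)+O(1/N).
\end{equation}
The $e_j$ are bounded and have stationary mean zero. By Lemma \ref{lem:block}(b),
\begin{equation}\label{eq:e}
|\E[e_j|\cF_{j-1}]|\le C/N,\qquad\E[e_j^2|\cF_{j-1}]\le CN^{-2}\log^2N .
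\end{equation}

We approximate $B_M(\bar\theta f)$ by a quadratic form in finitely many variables. Given a finite family $(g_a)\subset C_c^\infty(\R^3)$, let
\[
Z_k^a:=N^{-5/2}\sum_{j\le k}\ip{g_{a,N}}{\xi_j},\qquad h_k:=\bar\theta f_k-N^{-1/2}\sum_aZ_k^a\,g_{a,N},
\]
and, with $\Delta Z_j:=Z_j-Z_{j-1}$,
\[
D_k:=\sum_{j\le k}\big(e_j+\tfrac12|\Delta Z_j|^2\big)-B_k(h),\qquad\bar D_k:=D_k-\E D_k .
\]
Deterministically,
\begin{equation}\label{eq:hdet}
|\Delta Z_j|\le\frac{C'}{\sqrt N},\qquad\|h_j\|_\infty+\|h_j\|_{(0)}\le C',\qquad|h_j-h_{j-1}|\le C'\Big(|\xi_j|+\frac1N\Big).
\end{equation}
Since $\frac12|Z_M|^2=\sum_j(Z_{j-1}\cdot\Delta Z_j+\frac12|\Delta Z_j|^2)$, we obtain
\begin{equation}\label{eq:Y2}
Y=c_N-\tfrac12|Z_M|^2+D_M+O(1/N).
\end{equation}
The next three lemmas are proved in Sections \ref{sec:expo}--\ref{sec:mean}.

\begin{lemma}[Exponential bounds]\label{lem:expo}
For each $\gep\in(0,1)$ there are a finite family $(g_a)$ and $\delta>0$ such that, for $1\le t\le\delta N$,
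\begin{align}
\Q\Big(\max_{j\le M}N\nw{h_j}^2>\gep t\Big)&\le Ce^{-t},\label{eq:htail}\\
\Q\Big(\max_{j\le M}|D_j|>C'+C\sqrt\gep\,t\Big)&\le Ce^{-t}.\label{eq:Dtail}
\end{align}
As $\gep\to0$, the operators $\Pi_\gep:=\sum_ag_a\otimes g_a$ on $L^2(\R^3)$ stay bounded and converge strongly to multiplication by $\theta$.
\end{lemma}

From now on $(g_a)$ is this family. By \eqref{eq:hdet} and \eqref{eq:htail}, for every $m<\infty$,
\begin{equation}\label{eq:hmom}
\big\|\max_jN\nw{h_j}^2\big\|_{L^m(\Q)}\le C_m\gep .
\end{equation}
By \eqref{eq:S4}, the strong convergence of $\Pi_\gep$ implies
\begin{equation}\label{eq:HS}
2\gl\gk^2H^{-1/2}\phi\,\Pi_\gep\,\phi H^{-1/2}\longrightarrow H^{-1/2}VH^{-1/2}\quad\text{in Hilbert--Schmidt norm.}
\end{equation}

\begin{lemma}[Increments]\label{lem:incr}
We have $\max_j|\E D_j|\le C'$, and $|\E(D_j-D_{j-1})|\le C'/N$ for $j>3L$. If $0\le j<k\le M$, $k\ge M/3$ and $u\in(0,1]$, then
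\[
\Q(|\bar D_k-\bar D_j|>u)\le C\gep u^{-2}(k-j)/N .
\]
\end{lemma}

\begin{lemma}[The mean]\label{lem:mean}
$\E Y\to-\frac1{2\gl}\int V\mathsf r$.
\end{lemma}

\subsection{Conclusion: Proof of Propositions \ref{pr:tail} and \ref{pr:llt}}
We first transfer the bounds on $\bar D_M$ to the events $\{X\in J\}$ without losing the factor $N^{-1/2}$.

\begin{lemma}\label{lem:slice}
Uniformly over intervals $J$ of length one,
\begin{align}
\sqrt N\,\bQ(|\bar D_M|>u,X\in J)&\le C\gep u^{-2}+o(1)&&\text{for fixed }u\in(0,1],\label{eq:slice1}\\
\sqrt N\,\bQ(|\bar D_M|>v+1,X\in J)&\le C'e^{-cv/\sqrt\gep}+C'e^{-c'N}&&\text{for all }v\ge0.\label{eq:slice2}
\end{align}
\end{lemma}

\begin{proof}
Let $j_k:=\lfloor(1-2^{-k})M\rfloor$ for $0\le k\le k_*$, where $k_*$ is the last index with $j_k\le M-L$, and let $j_{k_*+1}:=M$. Put $u_k:=u2^{-k/8}/12$, so that $\sum_{k\ge1}u_k<u$, and
\[
A_k:=\{|\bar D_{j_k}-\bar D_{j_{k-1}}|>u_k\}.
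\]
Lemma \ref{lem:incr} gives $\Q(A_k)\le C\gep u^{-2}2^{-3k/4}$ for $k\le k_*$. By \eqref{eq:local},
\[
\sum_{k\le k_*}\sqrt N\,\bQ(A_k,X\in J)\le C\gep u^{-2}\sum_k2^{k/2-3k/4}+o(1).
\]

For the last interval we claim that $\bQ[(D_j-D_{j-1})^2]\le C'/N$ when $j\ge M/2$. In \eqref{eq:QQ} we may replace $W(\hat S_M)$ by $CW(\hat S_j)$. Given $\cF_{j-2}$, the law of the next two blocks weighted by $W(\hat S_j)$ is at most $CW(\hat S_{j-2})$ times their law under the simple walk, by \eqref{eq:density}. Under the simple walk, Lemma \ref{lem:block}(b,d) bounds the second moments of $e_j$ and $N^{-2}\ip{h_{j-2}}{\xi_j}$ by $C\nw{h_{j-2}}^2+C'/N$. The variable $N^{-2}|\ip{h_{j-1}-h_{j-2}}{\xi_j}|$ is at most $C'$. Its mean is at most $C'/N$, because two adjacent blocks share $O(N)$ sites on average. The claim now follows from \eqref{eq:holder} and \eqref{eq:hmom}. By Chebyshev's inequality and $2^{k_*}\le N$,
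\[
\bQ(A_{k_*+1})\le C'u^{-2}L^2N^{-3/4}.
\]
This proves \eqref{eq:slice1}.

For \eqref{eq:slice2}, take $u=1$ and let $P_v:=\Q(\max_j|\bar D_j|>v)$. By \eqref{eq:Dtail} and Lemma \ref{lem:incr}, $P_v\le C'e^{-cv/\sqrt\gep}+Ce^{-\delta N}$. If $|\bar D_M|>v+1$, consider the first $k$ with $|\bar D_{j_k}|>v+u_1+\dots+u_k$. For this $k$, the event $A_k':=A_k\cap\{|\bar D_{j_k}|>v\}\in\cF_{j_k}$ occurs. For $k\le k_*$,
\[
\Q(A'_k)\le\Q(A_k)^{5/6}P_v^{1/6}\le C2^{-5k/8}P_v^{1/6},
\]
and these bounds remain summable after the use of \eqref{eq:local}. In the same way, \eqref{eq:holder} gives
\[
\bQ(A'_{k_*+1})\le C'(L^2N^{-3/4})^{5/6}\big(P_v^{1/q}+e^{-cN}\big)^{1/6}.
\]
As $5/8>1/2$, \eqref{eq:slice2} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:llt}]
Include $Z_M$ and the given test functions among the coordinates of $\bZ_M$. Sum Lemma \ref{lem:skel}(c) over the starting point, using Lemma \ref{lem:skel}(b) for domination. Together with Lemma \ref{lem:mean}, this gives the proposition with $Y$ and $Y_\infty$ replaced by
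\[
Y^\gep:=\E Y-\tfrac12\big(|Z_M|^2-\E|Z_M|^2\big),\qquad
Y^\gep_\infty:=-\frac1{2\gl}\int V\mathsf r-\frac{\gk^2}2\sum_a\big(\zeta(g_a)^2-\operatorname{Var}\zeta(g_a)\big).
\]
By \eqref{eq:Y2}, $Y-Y^\gep=\bar D_M+O(1/N)$, which is controlled by \eqref{eq:slice1}. By \eqref{eq:HS}, $Y^\gep_\infty\to Y_\infty$ in $L^2$, also given $\omega_0=0$. Let $\gep\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:tail}]
Summing Lemma \ref{lem:skel}(b) over the starting point gives
\begin{equation}\label{eq:chernoff}
\bQ\big[e^{\alpha\cdot\Xi_{[M]}};X\in J\big]\le C'N^{-1/2}e^{M\Lambda_N(\alpha)}+C'e^{-c'N}.
\end{equation}
The case $\alpha=0$ is \eqref{eq:tail1}.

Fix $\beta_1<\beta'<\beta''<1$ and $\gl<\gl'<\gl''<\gl\beta''/\beta'$. By \eqref{eq:tail1}, we may assume in \eqref{eq:tail2} that $t$ exceeds a large constant. On the event in \eqref{eq:tail2} we have $Y\le-t$. So, by \eqref{eq:Y2},
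\[
|\bar D_M|>\tfrac12(1-\beta'')t+1\qquad\text{or}\qquad\tfrac12|Z_M|^2\ge\beta''t .
\]
For small $\gep$, and then small $\delta$, \eqref{eq:slice2} gives the required bound in the first case.

In the second case take $\bZ_M=(X/\sqrt N,\zeta_n(\nabla\theta),Z_M)+o(1)$. The Legendre transform of $\frac12\alpha\cdot\Sigma\alpha$ at a point $(0,0,z)$ is
\[
\inf\big\{\ip\eta{H\eta}\colon\eta\in\cT,\ z_a=2\gk\ip{g_a\phi}\eta\text{ for all }a\big\}.
\]
For such $\eta$ and small $\gep$, \eqref{eq:HS} yields $\frac\gl2|z|^2=2\gl\gk^2\ip{\phi\eta}{\Pi_\gep\phi\eta}\le\beta'\ip\eta{H\eta}$. So the Legendre transform exceeds $\gl''$ on the compact set $\{(0,0,z)\colon\frac12|z|^2=\beta''\}$. Hence finitely many open half-spaces
\[
\{\mathbf z\colon\alpha\cdot\mathbf z-\tfrac12\alpha\cdot\Sigma\alpha>\gl''\}
\]
cover a neighbourhood of this set. They also cover its dilations by factors larger than one. The first four coordinates of $\bZ_M/\sqrt t$ are $O(\sqrt\delta+t^{-1/2})$. So for small $\delta$ and large $t$, the point $\bZ_M/\sqrt t$ lies in one of the half-spaces. Apply \eqref{eq:chernoff} with $\alpha\sqrt{t/N}$ in place of $\alpha$. Each half-space contributes at most
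\[
C'N^{-1/2}\exp\big(-t(\gl''-C'\sqrt\delta-o(1))\big)+C'e^{-c'N}.
\]
For small $\delta$ this proves \eqref{eq:tail2}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:expo}}\label{sec:expo}
We show that $f_j$ is of order $N^{-1/2}$ in the strong norm, with Gaussian tails, and that $B_k(h)$ is controlled by the weak norm of $h$. The gap between the two norms makes a finite-rank approximation possible.

\medskip\noindent\textbf{Step 1.} \emph{Regeneration.}
We use the usual splitting construction \cite{MT}. After block $j$, toss a coin with success probability $c_01_{\mathcal B}(\hat S_{j-1})\upsilon(\hat S_j)/\T(\hat S_{j-1},\hat S_j)$, and include the result in $\cF_j$. The walk remains Markov for this filtration. Let $\tau_0:=0$, and let $\tau_1<\tau_2<\dots$ be the times of success. For $i\ge1$, let $\cG_i$ be generated by $\tau_i$ and by the blocks and coins up to $\tau_i-1$. The process after $\tau_i$ has law $\Q_\upsilon$ and is independent of $\cG_i$.

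The cycles $\mathcal C_i:=(\tau_i,\tau_{i+1}]$ have independent lengths $T_i$. The drift inequality of Lemma \ref{lem:skel}(a) with $s=\frac12$ gives $\E e^{cT_i}\le C$. Under $\Q_\upsilon$, the expected occupation measure of $(\hat S_j)_{j<\tau_1}$ is invariant, so
\begin{equation}\label{eq:cyclemean}
\E_\upsilon\sum_{j\le\tau_1}\xi_j=0 .
\end{equation}
For $j\in\mathcal C_i$ put $j^-:=\max(\tau_i-1,0)$. For $j\ge2$ put $a_j:=j-(j-1)^-$. This variable is $\cF_{j-2}$-measurable, and $a_j\ge j-j^-$. We need four facts, in which $t\ge1$.

\smallskip
(F1) \emph{For $\rho>0$, with probability at least $1-Ce^{-t}$,}
\[
\max_{j\le M}a_j\le C(t+\log N),\qquad\sum_{j\le M}\min(1,\rho a_j)\le C(\rho N+t).
\]
Indeed, $a_j\le3T_i$ if $j-1\in\mathcal C_i$, and $\E\exp(cT_i\min(1,3\rho T_i))\le1+C\rho$.

\smallskip
(F2) \emph{If $A_j\ge0$ is adapted and $m_j:=\E[e^{A_j}-1|\cF_{j-2}]$, then $\sum_{j\le M}A_j\le\sum_{j\le M}m_j+2t$ with probability at least $1-2e^{-t}$.} Indeed, $\exp\sum(A_j-m_j)$ is a supermartingale along the even indices, and also along the odd ones.

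\smallskip
(F3) \emph{There is $\rho_0>0$ such that, if $A_j\ge0$ is adapted and $\E_\chi[e^{4A_j}|\cF_{j-2}]\le1+\rho_0$ for all $j$, with $\chi\in\{\nu,\upsilon\}$, then $\E_\chi\exp\sum_{j\le\tau_1}A_j\le C$.} Indeed, two applications of the Cauchy--Schwarz inequality bound the contribution of $\{\tau_1=k\}$ by $(1+\rho_0)^{k/4}\Q_\chi(\tau_1=k)^{1/2}$.

\smallskip
(F4) \emph{Let $v_j$ take values in a Hilbert space, and put $v_i^*:=\sum_{j\in\mathcal C_i}\|v_j\|$. Suppose that, for $i\ge1$, $(v_j)_{j\in\mathcal C_i}$ is $\cG_{i+2}$-measurable and}
\[
\E\Big[\sum_{j\in\mathcal C_i}v_j\,\Big|\,\cG_i\Big]=0,\qquad\E\big[(v_i^*)^2e^{v_i^*}\,\big|\,\cG_i\big]\le t/M .
\]
\emph{Then $\max_{k\le M}\|\sum_{\tau_1<j\le k}v_j\|\le6t$ with probability at least $1-Ce^{-t}$.}

To see this, recall Pinelis' inequality \cite[Theorem 3.1]{Pi}: if the increments $d_i$ of a Hilbert-valued martingale started at $0$ satisfy $\sum_i\E[e^{\|d_i\|}-1-\|d_i\|\,|\,\text{past}]\le t$, then its norm reaches $2t$ with probability at most $2e^{-t}$. Apply it to the even and to the odd cycles among the first $M$. For the incomplete cycle, Markov's inequality gives $\Q(\max_{1\le i\le M}v_i^*>2t)\le e^{-2t}$. In the applications we set $v_j=0$ when $j^->M$.

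\medskip\noindent\textbf{Step 2.} \emph{The size of $f$.}
We claim that for every deterministic function $|\chi|\le1$ and $1\le t\le\delta N$,
\begin{equation}\label{eq:ftail}
\Q\Big(\max_{k\le M}\ns{\chi f_k}>C\rho\sqrt{t/N}\Big)\le Ce^{-t}.
\end{equation}
Here $\rho=1$ in general. Any fixed $\rho\in(0,1)$ is allowed if $\chi$ vanishes on $\{|x|\le RN\}$ with $R\ge R(\rho)$.

By Lemma \ref{lem:block}(c) and (F3), the variable $\sum_{j\le\tau_1}N\ns{\,|\chi\xi_j|\,}$ has a bounded exponential moment under $\Q_\nu$ and $\Q_\upsilon$. Its $L^4(\Q_\upsilon)$ norm is at most $C\rho$. In the second case this holds because $N\|\chi p\|_{(0)}$, and the probability that the cycle leaves $\{|x|\le RN\}$, tend to zero as $R\to\infty$, uniformly in large $N$. Write
\[
\chi f_k=\sum_{j\le k}\chi(1-f_{j^-})\xi_j+\sum_{j\le k}\chi(f_{j^-}-f_{j-1})\xi_j .
\]
The following bounds hold with probability at least $1-Ce^{-t}$.

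In the first sum, the cycle $\mathcal C_0$ contributes at most $Ct/N$. For the other cycles apply (F4) to $v_j:=c\rho^{-1}\sqrt{tN}\,\chi(1-f_{j^-})\xi_j$. The centring is \eqref{eq:cyclemean}. The moment condition follows from the Cauchy--Schwarz inequality if $c$ and $\sqrt\delta/\rho$ are small. These cycles thus contribute at most $C\rho\sqrt{t/N}$.

For the second sum let $A_j:=N\ns{\,|(f_{j^-}-f_{j-1})\xi_j|\,}$. We have $|f_{j^-}-f_{j-1}|\le C\min(1,\sum_{j^-<i<j}|\xi_i|)$. By Lemma \ref{lem:block}(a,c), given $\cF_{j-2}$, the variable $A_j$ has bounded exponential moments of every order, and its mean is at most $CN(a_jN^{-2})^{4/5}$. H\"older's inequality, in the form $\E[Ae^A]\le(\E A)^{9/10}(\E Ae^{10A})^{1/10}$, gives
\[
m_j\le C\min(1,N^{-27/50}a_j).
\]
By (F1) and (F2), the second sum has norm at most $C(N^{23/50}+t)/N$. This is at most $\rho\sqrt{t/N}$ for small $\delta$ and large $N$, and \eqref{eq:ftail} follows.

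\medskip\noindent\textbf{Step 3.} \emph{The size of $B(h)$.}
Let $K,\rho>0$. In this step $h$ is any adapted sequence with $h_0=0$, $|h_j|\le K$ and $|h_j-h_{j-1}|\le K(|\xi_j|+1/N)$. We claim that, for $1\le t\le\delta N$,
\begin{equation}\label{eq:Btail}
\Q\Big(\max_{k\le M}|B_k(h)|>C'+C\rho t,\ \max_{k\le M}\nw{h_k}\le\rho\sqrt{t/N}\Big)\le Ce^{-t}.
\end{equation}
The constants $C'$ and $\delta$ depend on $K$ and $\rho$, but $C$ does not.

Let $\Theta:=c/\rho$ with $c$ small, and
\[
v_j:=\Theta N^{-2}\ip{h_{j^-}}{\xi_j}\,1\{\nw{h_{j^-}}\le\rho\sqrt{t/N}\}.
\]
These variables vanish on $\mathcal C_0$. Condition on $\cG_i$, which fixes $h_{j^-}$ on $\mathcal C_i$. Fix $r\in(2,80/39)$. Lemma \ref{lem:block}(d), H\"older's inequality and the exponential tail of $T_i$ give
\[
\|v_i^*\|_{L^r}\le C\Theta\big(\rho\sqrt{t/N}+KN^{-1}\log N\big)\le Cc\sqrt{t/N}.
\]
For a fixed function $h$ as in the indicator, $\Theta N^{-2}|\ip h{\xi_j}|$ is bounded by $CK\Theta$. Its mean given $\cF_{j-2}$ is at most $C\sqrt\delta+o(1)$. For small $\delta$, (F3) therefore bounds $e^{v_i^*}$ by $C$ in $L^{r/(r-2)}$. So (F4) applies when $c$ is small, and it bounds the partial sums of $v_j/\Theta$ by $C\rho t$.

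It remains to sum $A_j:=\Theta N^{-2}|\ip{h_{j-1}-h_{j^-}}{\xi_j}|$. These variables are bounded by $C'$, and Lemma \ref{lem:block}(a) gives $m_j\le C'a_j/N$. On the event in (F1) we have $\max a_j\le C\delta N$. Using (F1) with parameter $1/(C\delta N)$, we get $\sum a_j/N\le C+C\delta t$. For small $\delta$, (F2) now gives $\sum A_j\le C'+3t$. This proves \eqref{eq:Btail}.

\medskip\noindent\textbf{Step 4.} \emph{Choice of the functions $g_a$.}
Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$, $|\nabla\chi|\le1$ and $\chi=1$ on the ball of radius $R$. Put $\vartheta:=\chi\sqrt\theta$. Fix a smooth, even, compactly supported probability density with nonnegative Fourier transform, and let $\mathsf m$ be its rescaling to a small length $\iota$. Expand $\mathsf m$ in a Fourier series on a large cube. The coefficients are nonnegative, so
\[
\vartheta(x)\mathsf m(x-y)\vartheta(y)=\sum_{a\ge1}g_a(x)g_a(y),
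\]
where each $g_a$ is a multiple of $\vartheta$ times a sine or a cosine. The series converges in $C^1$. We keep finitely many terms. Let $\mathsf m*$ and $\Pi'$ be the lattice operators obtained by sampling $\mathsf m$ and the remainder of the series on $N^{-1}\Z^3$, with weight $N^{-3}$. Since $f_k=\sum_{j\le k}(\xi_j-f_{j-1}\xi_j)$,
\begin{multline*}
h_k=(\bar\theta-\theta_N)f_k+(\theta_N-\vartheta_N^2)f_k+\vartheta_N\big(\vartheta_Nf_k-\mathsf m*(\vartheta_Nf_k)\big)\\
+\Pi'f_k-\frac1N\sum_aB_k(g_{a,N}f)\,g_{a,N}.
\end{multline*}
We make the weak norm of each term at most $\frac15\sqrt{\gep t/N}$ for all $k$, with probability at least $1-Ce^{-t}$.

The first term has norm $O(1/N)$. The second is handled by \eqref{eq:ftail}, with $R$ large.

For the third, multiplication by $\vartheta_N$ is bounded for $\nw\cdot$, uniformly in $R$. This follows by duality and interpolation from its boundedness on the discrete spaces $L^2$ and $H^1$. At frequency $\mathbf k\in[-\pi,\pi]^3$, the symbol of $1-\mathsf m*$ is at most $C\min(1,\iota N|\mathbf k|)+o(1)$ in modulus. So the third term has norm at most $C\iota^{1/20}\ns{\vartheta_Nf_k}$. We use \eqref{eq:ftail} and take $\iota$ small.

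By duality with $H^1$, the ratio $\|\Pi'f_k\|_{(0)}/\ns{f_k}$ is as small as we wish if enough terms are kept. This handles the fourth term.

Finally, \eqref{eq:ftail} and \eqref{eq:Btail} give $\max_{a,k}|B_k(g_{a,N}f)|\le C't$. Here the union bound over $a$ is absorbed by increasing $C'$. So the last term has norm at most $C't/N\le C'\sqrt\delta\sqrt{t/N}$, and we take $\delta$ small. This proves \eqref{eq:htail}.

As $\gep\to0$ we let $R\to\infty$ and $\iota\to0$, and we let the operator norm of the remainder tend to zero. This gives the statement on $\Pi_\gep$.

By \eqref{eq:hdet}, \eqref{eq:htail} and \eqref{eq:Btail}, $B_k(h)$ obeys the bound \eqref{eq:Dtail}. By \eqref{eq:e}, $\E[e^{\pm e_j/\sqrt\gep}|\cF_{j-1}]\le1+C'/N$, so the maximal inequality for supermartingales gives the same bound for $\sum_{j\le k}e_j$. Since $\sum|\Delta Z_j|^2\le C'$, \eqref{eq:Dtail} follows.\qed

\subsection{Proof of Lemma \ref{lem:incr}}\label{sec:incr}
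For $j\le3L$, \eqref{eq:e}, \eqref{eq:hdet} and Lemma \ref{lem:block}(a) give $\E|D_j-D_{j-1}|\le C'L/N$. These indices contribute $o(1)$ in $L^1$, and they only occur in intervals of length at least $M/4$. For $j>3L$, expanding $h_{j-1}-h_{j-L}$ gives $D_j-D_{j-1}=-b_j+d_j+d_j'$, where
\begin{gather*}
b_j:=N^{-2}\ip{h_{j-L}}{\xi_j},\qquad d'_j:=N^{-2}\sum_{j-L<i<j}\ip{f_{i-1}}{\bar\theta\xi_i\xi_j},\\
d_j:=e_j+\tfrac12|\Delta Z_j|^2+\sum_{j-L<i<j}\big(\Delta Z_i\cdot\Delta Z_j-N^{-2}\ip{\bar\theta\xi_i}{\xi_j}\big).
\end{gather*}
All the variables below are polynomially bounded, so each use of the mixing property costs a negligible error.

\medskip\noindent\textbf{Step 1.} \emph{The terms $b_j$.}
The mean of $b_j$ is negligible, and so is $\E b_ib_j$ for $j>i+L/2$. For $i\le j\le i+L/2$, condition on $\cF_{j-L}$ and treat the blocks from $i$ on as stationary. They are exponentially mixing by Lemma \ref{lem:skel}(a). Davydov's covariance inequality in $L^{80/39}$, Lemma \ref{lem:block}(d) and \eqref{eq:hmom} give $|\E b_ib_j|\le C\gep e^{-c(j-i)}/N$, up to a negligible error. So a sum of $m$ consecutive $b_j$ has variance at most $C\gep m/N$.

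\medskip\noindent\textbf{Step 2.} \emph{The terms $d_j$.}
By \eqref{eq:kac} with $u=|\xi_i|$, we have $\E\|\xi_i\xi_j\|_1^2\le CN^{7/3}$. Hence $\E d_j^2\le C'L^2N^{-5/3}$. Each $d_j$ depends on $L$ consecutive blocks. So a sum of $m$ of them has variance at most $C'mL^3N^{-5/3}=o(m/N)$.

For the mean, the function $y\mapsto\E_y\xi_2(x)$ is bounded by $C/N$ and is centred under $\hat\varpi$. Lemmas \ref{lem:skel}(a) and \ref{lem:block}(a) thus give
\begin{equation}\label{eq:cov}
\|\E_{\hat\varpi}[\xi_1\xi_{1+k}]\|_1\le CNe^{-ck},\qquad k\ge1 .
\end{equation}
Similarly $|\E_{\hat\varpi}\Delta Z_1\cdot\Delta Z_{1+k}|\le C'e^{-ck}/N$. So $|\E d_j|\le C'/N$.

\medskip\noindent\textbf{Step 3.} \emph{The terms $d'_j$.}
We first show that, for a deterministic function $|u|\le1$ with $\|u\|_1\le CN^2$ and for $k\le M$,
\begin{equation}\label{eq:test}
\E|\ip u{f_k}|\le CL(1+\|u\|_1)^{5/6}.
\end{equation}
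With $f_i:=0$ for $i<0$, write
\[
f_k=\sum_{i\le k}(1-f_{i-L})\xi_i+\sum_{i\le k}(f_{i-L}-f_{i-1})\xi_i ,
\]
and test against $u$. By Lemma \ref{lem:block}(a), the second sum and the first $L$ terms of the first sum contribute at most $CL\|u\|_1/N$. Each remaining term has second moment at most $C(1+\|u\|_1)^{5/3}/N$, by \eqref{eq:kac}. Two such terms at distance at least $L$ are orthogonal up to a negligible error. This proves \eqref{eq:test}.

Replacing $f_{i-1}$ by $f_{j-2L}$ in $d'_j$ costs at most $CL^2N^{-2}$ in $L^1$, by the bound on triple products. The function $u=\bar\theta\xi_i\xi_j$ may be treated as independent of $\cF_{j-2L}$, and $\E\|u\|_1\le CN$. By \eqref{eq:test} and Jensen's inequality,
\[
\E|d_j'|\le CL^2N^{-7/6}=o(1/N).
\]
The lemma follows from the three steps and the inequalities of Chebyshev and Markov.\qed

\subsection{Proof of Lemma \ref{lem:mean}}\label{sec:mean}
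Let $\Gamma_m(x):=\sum_{k=1}^m\operatorname{Cov}_{\hat\varpi}(w_1(x),w_{1+k}(x))$. By \eqref{eq:cov}, $\|\Gamma_\infty-\Gamma_m\|_1\le CNe^{-cm}$. The computation of the means in Section \ref{sec:incr} also applies to the empty family $(g_a)$, and it gives $\E B_M(\bar\theta f)=N^{-1}\ip{\theta_N}{\Gamma_\infty}+o(1)$. Expand $\bar\theta=\exp(-Mp-Mp^2/2+O(Mp^3))$ around $\theta_N$ in the definition of $c_N$, using $\gk\phi_N^2=\gk M\ell\varpi(1+O(N^{-2}))$. Then \eqref{eq:Y1} gives
\begin{equation}\label{eq:EY}
\E Y=N^{-1}\big\langle\theta_N,\ p+\tfrac12p^2-\Gamma_\infty-\gk\ell\varpi\big\rangle+o(1).
\end{equation}
Fix $m\ge1$, and let $p_m(x)$ be the stationary probability that $x$ is visited by block $1$ and by none of the next $m$ blocks. We compute it in two ways. By inclusion--exclusion and Lemma \ref{lem:block}(a),
\begin{equation}\label{eq:pm1}
\|p_m-(p-mp^2-\Gamma_m)\|_1\le C_m .
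\end{equation}

On the other hand, let $\mathsf e_k(x):=\Q_x(S_i\ne x,\ 1\le i\le k)$. Decomposing at the last visit, and using $\mathsf e_{2k}=\mathsf e_{2k+1}$ to account for parity, we get
\[
p_m(x)=\varpi(x)\sum_{m\ell\le k<(m+1)\ell}\mathsf e_k(x).
\]
The same decomposition gives $\sum_{i\le k}Q^i(x,x)\mathsf e_{k-i}(x)=1$. By \eqref{eq:density}, $Q^i(x,x)\le C_mi^{-3/2}$ in this range. Consequently $0\le\mathsf e_{k-i}-\mathsf e_k\le C_m\sum_{k-i<j\le k}j^{-3/2}$. It follows that
\[
\mathsf e_k(x)=1/G_k(x)+O(1/k),\qquad G_k(x):=\sum_{i\le k}Q^i(x,x).
\]
Again by \eqref{eq:density}, $|Q^i(x,x)-\mathsf P^i(0,0)|\le C_mi^{-1/2}N^{-2}$. So $N(G_k-1/\gk)$ is bounded. Let $x/N\to z$ and $k/N^2\to t$. The local limit theorem, the invariance principle for bridges and the Feynman--Kac formula give
\[
N\big(G_k(x)-1/\gk\big)\to\int_0^t\Big(e^{-sH}(z,z)-\Big(\frac3{2\pi s}\Big)^{3/2}\Big)\dd s-\int_t^\infty\Big(\frac3{2\pi s}\Big)^{3/2}\dd s.
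\]
Write this limit as $\mathsf r_t(z)+t\phi^2(z)$. By the spectral gap of $H$, $\mathsf r_t\to\mathsf r$ uniformly as $t\to\infty$. By dominated convergence, up to an error $o(N)$ in $\|\cdot\|_1$,
\begin{equation}\label{eq:pm2}
p_m=\gk\ell\varpi-\frac{\gk^2\phi_N^2}{N^2}\int_m^{m+1}\mathsf r_{t}(\cdot/N)\,\dd t-\big(m+\tfrac12\big)p^2 .
\end{equation}
Compare \eqref{eq:pm1} with \eqref{eq:pm2}, insert the result in \eqref{eq:EY}, and let $N\to\infty$ and then $m\to\infty$. We obtain $\E Y\to-\gk^2\int\theta\phi^2\mathsf r=-\frac1{2\gl}\int V\mathsf r$.\qed

\section{Proof of Theorem \ref{thm:contig}: Contiguity}\label{sec:contig}

The law of $S-S_0$ under $\Q$ is $\bP_n^\phi$ conditioned on an even centre. All the arguments above apply equally to odd sites, and both conclusions are preserved under mixtures. By \eqref{eq:master}, it is therefore enough to compare $\bM/C(b)$ with $\Q$. Let $j:=\lceil sn/\ell\rceil$. By \eqref{eq:local}, uniformly in $A\in\cF_j$,
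\begin{equation}\label{eq:dom}
\sqrt N\,\bQ(A,|X|\le K)\le C_{s,K}\,\Q(A)+o(1).
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{Proof of (i).}
Let $A_n\in\cF_j$. If $\Q(A_n)\to0$, then $\bM(A_n)\to0$, by \eqref{eq:dom} and the bound $\bM(|X|>K)\le Ce^{-cK}$.

Conversely, suppose that $\Q(A_n)\ge\rho>0$ along a subsequence. Let $\Xi$ correspond to the test functions $\gk\theta$ and $\nabla\theta$. By Lemma \ref{lem:skel}(a), $(S_0/N,\hat S_j/N,\bZ_j)$ is tight under $\Q$. After shrinking $A_n$ and halving $\rho$, we may assume that this vector is bounded on $A_n$. The matrix $\Sigma$ is non-degenerate by \eqref{eq:coord}. Lemma \ref{lem:skel}(c), applied from time $j$ on, gives
\[
\liminf\sqrt N\,\bQ\big[\mathsf k(\zeta_n(\nabla\theta));A_n,\ X\in[-K-1,-K]\big]\ge c'>0,
\]
with $c'$ independent of $K$. By Proposition \ref{pr:llt}, $\limsup\sqrt N\,\bQ(Y>K,X\in[-K-1,-K])$ tends to zero as $K\to\infty$. Fixing $K$ large, we obtain $\liminf\bM(A_n)\ge\frac12c'\mathfrak a^3e^{-\gl(K+1)}>0$.

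\medskip\noindent\textbf{Step 2.} \emph{Proof of (ii).}
Let $A_n$ depend only on $S_0$ and on the blocks with indices in $(i,k]$, where $k\le j$ and $k-i=o(N)$. We must show that $\bM(A_n)-\Q(A_n)\bM(1)\to0$. We may assume that $k/N$ converges.

Consider the density of $\bM$ with respect to $\sqrt N\bQ$. With an arbitrarily small error in $L^1(\sqrt N\bQ)$, uniformly in large $N$, it can be replaced by $F(X,\bZ_M)$, for a suitable $\Xi$ and a continuous compactly supported $F$. Indeed, Proposition \ref{pr:tail} allows us to truncate $X$. Proposition \ref{pr:llt} allows us to smooth the indicator of $\{X+Y\le0\}$. Finally, \eqref{eq:slice1} allows us to replace $Y$ by $Y^\gep$.

Apply Lemma \ref{lem:skel}(c) from time $k$ on, on the event that $(\hat S_k/N,\bZ_k)$ lies in a large compact set, and use \eqref{eq:dom} on the complement. This yields a bounded continuous function $\Psi$, independent of $(A_n)$, such that
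\[
\sqrt N\,\bQ[F(X,\bZ_M);A_n]=\E[\Psi(\bZ_k);A_n]+o(1).
\]
Since $k-i=o(N)$, the vector $\bZ_k$ differs by $o(1)$ in $L^2(\Q)$ from $N^{-1/2}\sum_{L<m\le i-L}\Xi_m$. By the mixing property, this sum is independent of $A_n$ up to a negligible error. So the right-hand side equals $\Q(A_n)\,\E\Psi(\bZ_k)+o(1)$. Comparing with the case where $A_n$ is the whole space completes the proof.\qed

\appendix
\section{Technical estimates}\label{app}

\subsection{Proof of Lemma \ref{lem:skel}}
(a) By \eqref{eq:density},
\[
\frac{\T W^s(y)}{W^s(y)}=\bE_y\Big[\Big(\frac{\phi_N(S_\ell)}{\phi_N(y)}\Big)^{1-s}\exp\Big(-N^{-2}\sum_{i<\ell}U_N(S_i)+o(1)\Big)\Big].
\]
This is bounded, because $\log\phi$ is Lipschitz. For $s=1$ it is at most $1-c$ outside a ball of radius $CN$, because $U(\infty)>0$. It is continuous in $s$, uniformly in $y$ and $N$. So the same holds for some $s_0>1$, and then for $s\in[\frac12,s_0]$ by Jensen's inequality. By \eqref{eq:density} and the local limit theorem, $\T(y,\cdot)\ge c_R\upsilon$ for $|y|\le RN$, for every $R$. Harris' theorem \cite{HM} turns such a drift and minorization into geometric convergence in the norm $\sup|F|/W^s$. Its constants depend only on those of the hypotheses, so they are uniform in $N$.

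\medskip
(b) We use the spectral method, see \cite{HH}. Let $\T_\alpha F(y):=\E_y[e^{\alpha\cdot\Xi_1}F(\hat S_1)]$. As $\Xi_1$ is bounded, this is an analytic perturbation of $\T$, uniformly in $N$, for both weights $W^{1/2}$ and $W$. For small complex $\alpha$ we get
\[
\T_\alpha^m=e^{m\Lambda_N(\alpha)}\mathcal P_\alpha+O(e^{-c'm}),
\]
with a rank-one projection $\mathcal P_\alpha=1\otimes\hat\varpi+O(|\alpha|)$. The leading eigenfunction is the same for both weights, so $|\mathcal P_\alpha W|\le C'W^{1/2}$. We have $\Lambda_N(0)=0$ and $\nabla\Lambda_N(0)=0$. The Hessian $\Sigma_N$ at $0$ is the sum of the stationary covariances of $(\Xi_j)$.

These covariances decay exponentially, uniformly in $N$. By \eqref{eq:density} and Donsker's theorem, the rescaled stationary walk converges to the stationary diffusion with semigroup $\phi^{-1}e^{-tH}\phi$. The asymptotic variance of the additive functional of this diffusion associated with $g$ is $2\ip{g\phi}{H^{-1}(g\phi)}$. With Lemma \ref{lem:block}(b), whose proof below does not use the present lemma, this gives $\Sigma_N\to\Sigma$. The statements on $\bZ_M$ follow from (a).

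Since $\theta\phi$ is not proportional to $\phi$, we have $\sigma>0$. Let $\mathbf e$ be the first unit vector. For small real $\alpha$ and $u$, we get $\operatorname{Re}\Lambda_N(\alpha+\mathrm iu\mathbf e)\le\Lambda_N(\alpha)-c'u^2$. Bound $1_J$ by a nonnegative function whose Fourier transform is supported near the origin, and integrate over $u$. This proves the inequality in (b).

\medskip
(c) By the usual approximation argument for local limit theorems, it suffices to treat $F(t,\mathbf z,z)=F_1(t)e^{\mathrm i\alpha\cdot\mathbf z}F_2(z)$, where the Fourier transform of $F_1$ has compact support. Fourier inversion leads to the operators $\T^m_{\alpha(u)}$ with $\alpha(u):=\mathrm i(u\mathbf e+\alpha/\sqrt N)$. After the substitution $u\mapsto u/\sqrt N$, small $u$ give the stated limit. This follows from the expansion in (b), dominated convergence and $\hat\varpi(WF_{2,N})\to\int F_2\phi$.

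It remains to show that $\|\T^m_{\alpha(u)}\|\le C'e^{-c'm}$ for $u$ in a compact subset of $\R\setminus\{0\}$. Condition on $\hat S_0,\hat S_1\in\mathcal B$. Along subsequences, $\Xi_1^1$ converges in law to $\gk\int_0^1\theta(\mathsf b_t)\dd t$ minus a constant, where the law of $\mathsf b$ is equivalent to that of a Brownian bridge. The support of this variable is a non-degenerate interval, so its characteristic function has modulus less than one at $u\ne0$. By compactness and (a),
\[
|\T_{\alpha(u)}F|\le\T'|F|,\qquad\T':=\T-c'1_{\mathcal B}\otimes\upsilon\ge0 .
\]
For a large constant $K$, the drift inequality gives $\T'(K+W)\le(1-c'')(K+W)$ with $c''>0$. This is the required bound.\qed

\subsection{Proof of Lemma \ref{lem:block}}\label{app:block}
On one block, the density \eqref{eq:density} is at most $\mathcal D:=Ce^{C|S_\ell-S_0|/N}$, whose moments under $\bP_y$ are bounded. The Gaussian bound for the simple walk gives $Q^k(x,y)\le Ck^{-3/2}e^{-c|x-y|^2/k}$ for $1\le k\le\ell$. Hence
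\begin{equation}\label{eq:heat}
Q^k(x,y)\le C\min(k,\ell)^{-3/2},\qquad k\ge1,
\end{equation}
and an initial law bounded by $CN^{-3}$ remains so, with a larger constant, at all times. We shall also use Kac's inequality: for $u\ge0$, the $m$th moment of $\sum_{k\le\ell}u(S_k)$ is at most $m!$ times the $m$th power of the supremum of its mean over starting points.

\medskip
(a) Bound $w_j$ by $l_j$ and sum \eqref{eq:heat} over the times of the visits. For a time at distance $k\ge1$ from another block, the sum over that block is at most $C\min(k,\ell)^{-1/2}$. The bounds for $w$ follow from $\sum_{k\le\ell}k^{-1/2}\le CN$ and $\sum_{k\le\ell}k^{-1/2}(\ell+1-k)^{-1/2}\le C$. They pass to $\xi$ because $p\le C/N$ and $\|p\|_1\le\ell$. For \eqref{eq:kac}, apply the Markov property at the first visit to each site, and use
\[
\sup_y\E_y\sum_{k\le\ell}u(S_k)\le1+\sum_{k\ge1}\min(1,C\|u\|_1k^{-3/2})\le C(1+\|u\|_1)^{2/3}.
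\]

\medskip
(b) By \eqref{eq:density}, a loop of length $i\le\ell$ has the same probability for the two walks up to a factor $1+O(i/N^2)$. Hence $\mathsf e_k(x)=\gk+O((k+1)^{-1/2})$ for $k\le\ell$. The last-visit formula $\E_yw_1(x)=\sum_{i=1}^\ell Q^i(y,x)\mathsf e_{\ell-i}(x)$ now gives the estimate on $p$, and also $\E_y\ip h{w_1-\gk l_1}=O(N)$. Moreover $\xi_1-\gk(l_1-\ell\varpi)$ and $w_1-\gk l_1$ differ by $O(N)$ in $\|\cdot\|_1$.

Let $G$ be the Green function of the simple walk, so that $G-\mathsf PG=1_{\{0\}}$ and $G(0)=1/\gk$. Telescoping from the first visit to each site gives
\begin{multline*}
\ip h{l_1-w_1/\gk}=\sum_{i=1}^{\ell-1}\ \sum_{x\in\{S_1,\dots,S_i\}}h(x)\big(G(S_{i+1}-x)-\mathsf PG(S_i-x)\big)\\
-\sum_xh(x)w_1(x)\,\mathsf PG(S_\ell-x).
\end{multline*}
Under $\bP_y$ the first sum is a martingale. Its $i$th increment is at most $C\sum_{k\le i}(1+|S_i-S_k|)^{-2}$. By time reversal and Kac's inequality, this has $L^8$ norm $O(\log N)$. Burkholder's inequality bounds the $L^8$ norm of the martingale by $CN\log N$. The last sum is at most $C\sum_{k\le\ell}(1+|S_\ell-S_k|)^{-1}$, whose $L^8$ norm is $O(N)$. The Cauchy--Schwarz inequality with $\mathcal D$ gives the $L^4$ bound under $\Q_y$.

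\medskip
(c) We have
\[
(1+N^2(1-\mathsf P))^{-s}=\Gamma(s)^{-1}\int_0^\infty t^{s-1}e^{-t}e^{-tN^2(1-\mathsf P)}\dd t .
\]
So the kernel of this operator is nonnegative, which gives the monotonicity. For $s=9/10$ the kernel is at most $CN^{-9/5}(1+|x-y|)^{-6/5}$. Therefore
\[
\ns h^2\le CN^{-24/5}\sum_{x,y}\frac{|h(x)h(y)|}{(1+|x-y|)^{6/5}}.
\]
If $|h|\le1$, the sum over $y$ is at most $C|h(x)|\,\|h\|_1^{3/5}$, which gives the second claim. For $h=w_1$, we see that $N^2\ns{w_1}^2$ is at most $C$ times the average over $i\le\ell$ of
\[
N^{-4/5}\sum_{i\le k\le\ell}(1+|S_k-S_i|)^{-6/5}.
\]
By Kac's inequality each of these variables has a bounded exponential moment under $\bP_y$. Jensen's inequality, the bound on $\mathcal D$ and $\|p\|_{(0)}\le C/N$ give the last claim.

\medskip
(d) Consider the linear map $h\mapsto N^{-2}\ip h{l_1}$. By \eqref{eq:heat}, the $\ell^2$ norm of $Q^k(y,\cdot)$ is at most $Ck^{-3/4}$ for $1\le k\le\ell$. So $\sup_y\E_yN^{-2}\ip{|h|}{l_1}\le C\|h\|_{(0)}$. By Kac's inequality, the map is bounded from $\|\cdot\|_{(0)}$ to $L^4$.

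Next, let $\hat{\mathsf P}(\mathbf k)$ be the symbol of $\mathsf P$, so that $1-\hat{\mathsf P}(\mathbf k)\asymp|\mathbf k|^2$ on $[-\pi,\pi]^3$. Under $\bP$, the variable $(1-\hat{\mathsf P}(\mathbf k))\sum_{i\le\ell}e^{\mathrm i\mathbf k\cdot S_i}$ is $O(1)$ plus a martingale with increments $O(|\mathbf k|)$. Hence
\[
\Big\|N^{-2}\sum_{i\le\ell}e^{\mathrm i\mathbf k\cdot S_i}\Big\|_{L^4(\bP)}\le C\min\big(1,(N|\mathbf k|)^{-1}\big).
\]
The second moment of $N^{-2}\ip h{l_1}$ is at most
\[
CN^{-3}\sum_y\bE\Big[\mathcal D\,\Big|N^{-2}\sum_{i\le\ell}h(y+S_i)\Big|^2\Big]\le C\|h\|_{(1)}^2,
\]
by Plancherel's identity and the Cauchy--Schwarz inequality. Complex interpolation between the two bounds shows that the map is bounded from $\|\cdot\|_{(19/20)}$ to $L^{80/39}$. The same proof applies to the simple walk. Taking the mean under $\Q_{\hat\varpi}$ gives $N^{-2}|\ip h{\ell\varpi}|\le C\nw h$. Part (b) completes the proof.\qed

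\end{document}
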